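\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\FZ}{\mathrm{FZ}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{im}

\title{On the unstable cohomology and tautological rings of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the rational cohomology of $\M_g$ in every degree less than $g$. In even degrees, it is the polynomial ring on the $\kappa$ classes modulo the Faber--Zagier relations. In odd degrees, it is the space of linear dependencies among those relations. The same argument proves the Faber--Zagier conjecture in codimension at most $g/2$, for all $g$, in Chow and in cohomology. As a consequence, Faber's Gorenstein conjecture holds if and only if $g\leq 23$.
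\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Harer \cite{Harer} and Madsen--Weiss \cite{MW}, the rational cohomology of $\M_g$ is a polynomial ring on the classes $\kappa_i$ up to degree about $2g/3$. Relations appear immediately afterwards. Faber \cite{Faber} conjectured that the tautological ring $R^*(\M_g)\subseteq A^*(\M_g)$ generated by the $\kappa$ classes is Gorenstein with socle in codimension $g-2$. Faber and Zagier found an explicit list of relations, which Pandharipande and Pixton proved and conjectured to be complete \cite{PP}. This paper addresses two questions for all genera at once.

\begin{question}\label{q1}
What is $H^k(\M_g)$ beyond the stable range? When is it tautological?
\end{question}

\begin{question}\label{q2}
Are the Faber--Zagier relations complete? For which $g$ is $R^*(\M_g)$ Gorenstein?
\end{question}

\subsection{Summary of previous work}
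Concerning Question \ref{q1}:
\begin{itemize}
\item Canning and Larson \cite{CL} proved that the Chow and cohomology rings of $\overline{\M}_{g,n}$ are tautological for $3\leq g\leq 7$ and $2g+n\leq 14$. With Payne, they obtained results for all $g$ in small fixed degrees \cite{CLP}.
\item Galatius, Kupers and Randal-Williams \cite{GKRW} proved that the failure of Harer stability is periodic up to degree about $4g/5$. They did not compute the periodic groups in general.
\item Non-tautological classes are known in high degrees, for instance in $H^{22}(\M_{12})$ \cite{vanZelm} and in $H^{4g-6}(\M_g)$ \cite{CGP}.
\end{itemize}
Concerning Question \ref{q2}:
\begin{itemize}
\item Both conjectures hold for $g\leq 23$, by computations of Faber (see \cite{PP}).
\item Pixton \cite{Pixton} recently disproved the Gorenstein conjecture for $g=25$ by a computer search, which also proves the Faber--Zagier conjecture in that genus. He reports that the search also disproves the Gorenstein conjecture for $g=27,29$, but does not work for $g=24,26,28,30$. He asks for which $g$ the conjecture is true.
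\item Kong \cite[Section 4.2]{Kong} reports machine-generated arguments, not yet validated, for completeness when $g\leq 40$ or when the codimension is less than $2g/5$.
\end{itemize}

\subsection{Statement of main result}
Let $I$ be the set of positive integers not congruent to $2$ modulo $3$. Define
\[
C_0(z)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}z^i,\qquad
C_1(z)=\sum_{i\geq0}\frac{(6i)!}{(3i)!(2i)!}\frac{6i+1}{6i-1}z^i,\qquad C_{a+3}=zC_a,
\]
and, for variables $t_i$ of degree $i$,
\[
\Psi(z)=C_0(z)+\sum_{i\in I}t_iC_i(z),\qquad \log\Psi(z)=\sum_{i\geq 0}\ell_i(t)z^i.
\]
Let $V_{g,d}$ have as basis the partitions $\lambda$ with parts in $I$ such that $3d-g-1-|\lambda|$ is even and nonnegative. The Faber--Zagier relations are the image of the map
\[
\FZ_{g,d}\colon V_{g,d}\to\qq[\kappa_1,\kappa_2,\ldots]_d
\]
sending $\lambda$ to the coefficient of $t^\lambda$ in the degree $d$ part of $\exp(-\sum_{i\geq0}\ell_i\kappa_i)$, where $\kappa_0=2g-2$.

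\begin{thm}\label{main}
Let $g\geq2$ and $2d\leq g$. There is an exact sequence
\[
0\longrightarrow H^{2d-1}(\M_g)\longrightarrow V_{g,d}\xrightarrow{\ \FZ_{g,d}\ }\qq[\kappa_1,\kappa_2,\ldots]_d\longrightarrow H^{2d}(\M_g),
\]
and the last map is surjective if $2d<g$.
\end{thm}

Thus every Betti number of $\M_g$ below degree $g$ is given by the rank of an explicit matrix. Since the Faber--Zagier relations hold in Chow, we also obtain the following.

\begin{cor}\label{fzcor}
For $d\leq g/2$, the Faber--Zagier relations are the only relations in $R^d(\M_g)$, and $R^d(\M_g)$ injects into cohomology.
\end{cor}

Tautological generation holds with any number of marked points.

\begin{thm}\label{marked}
For $g\geq 2$, $n\geq 0$ and $2d<g$, the group $H^{2d}(\M_{g,n})$ is spanned by monomials in the $\kappa$ and $\psi$ classes.
\end{thm}

\begin{rem}[Odd classes]
The odd groups in Theorem \ref{main} can be nonzero. For $(g,d)=(10,5)$, the source and target of $\FZ_{g,d}$ have dimensions $5$ and $7$, while $\dim R^5(\M_{10})=3$ \cite{Faber}. Hence $H^9(\M_{10})\cong\qq$. We expect $\FZ_{g,d}$ to be injective for $2d<g$, but do not prove this. Nor do we prove the Faber--Zagier conjecture for $d>g/2$.
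\end{rem}

\subsection{Overview of the new techniques}
We do not construct cycles to pair with the $\kappa$ classes. Instead, we compute the homology of the stable moduli space relative to $\M_g$. Let $\sigma$ be the operation of adding a handle, and let $y$ be the homology class in genus $3$ dual to $\kappa_1$.
\begin{enumerate}
\item \emph{The homology of the arc complex modelled on triple covers of a disc vanishes below degree $g$.} We filter Harer's arc complex as in \cite{RW,Wahl,HVW}. The new point is that the third sheet cancels the terms which limit the usual argument to degree $2g/3$.

\medskip
\item \emph{The relative homology is $y$-periodic through degree $g$.} Cutting arcs gives an action of the $12$-dimensional Fomin--Kirillov algebra, and the sharp range comes from its Frobenius duality. The link between Hurwitz spaces, arc complexes and quantum shuffle algebras is from \cite{EVW,ETW}. The idea of controlling periodicity by a Hopf algebra is from \cite{RWchromatic}.

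\medskip
\item \emph{The Hodge star bounds the periodic homology by stable homology.} With coefficients in $\Lambda^*H_1$, it exchanges $\sigma$ with a second stabilization map, which we prove to be injective on periodic homology. The resulting upper bound equals the number of Faber--Zagier relations. This symmetry is the Fourier transform on the Jacobian, used in \cite{Polishchuk,Yin} to produce relations. We use it to exclude them.
\end{enumerate}

\subsection{The Gorenstein property}
Corollary \ref{fzcor} reaches just past the middle codimension $(g-2)/2$, which is enough to answer Pixton's question.

\begin{thm}\label{gor}
The ring $R^*(\M_g)$ is Gorenstein if and only if $g\leq 23$. The same holds for its image in cohomology.
\end{thm}

For odd $g\geq25$ and even $g\geq30$, the proof uses no computer. For $g\leq 23$ and $g=24,26,28$, it uses known computations of the ranks of the Faber--Zagier matrices.

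\subsection{Outline of the paper}
Section \ref{prelim} collects the results we use. Steps (1), (2) and (3) occupy Sections \ref{arcs}, \ref{fk} and \ref{periodic}. We pass to closed surfaces in Section \ref{closed} and prove Theorem \ref{gor} in Section \ref{final}.

\subsection{Notations and conventions}
We work over $\mathbb{C}$, with rational coefficients. We write $\Sigma_g^r$ for a surface of genus $g$ with $r$ boundary circles, $\Gamma_g^r$ for its mapping class group, and $H=H_1(\Sigma_g^1)$. The shift $[k]$ raises homological degree by $k$. Our operations on surfaces commute up to canonical coherent isomorphisms. We replace the resulting diagrams by equivalent strictly commutative ones before taking chains.

\section{Preliminaries on surfaces with boundary}\label{prelim}

\subsection{Stabilization}
Call one boundary circle the \emph{root}. Boundary connected sum makes $R=\bigoplus_gC_*(B\Gamma_g^1)$ an algebra, with graded commutative homology. It acts at the root on the analogous complexes for surfaces with further boundary circles, marked points or twisted coefficients. We call these complexes, and the cones of natural maps between them, \emph{modules}. Let $\sigma\in H_0(\Gamma_1^1)$ be the class of a point. We use three known facts.
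\begin{enumerate}
\item[(S1)] We have $H_1(\Gamma_2^r)=0$, and $H_2(\Gamma_3^1)=\qq y$ with $\langle\kappa_1,y\rangle\neq0$ (see \cite[Section 3]{GKRW}).
\item[(S2)] For $r\geq1$, we have $H_k(\Gamma_g^r,\Gamma_{g-1}^r)=0$ if $3k\leq 2g-2$ (see \cite{Wahl}). The stable cohomology with $m$ distinct marked points is $\qq[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_m]$ \cite{MW,Looijenga}.
\item[(S3)] For each $i$ there is a constant $c$ such that multiplication by $y$,
\[
H_{k-2}(\Gamma^1_{g-3},\Gamma^1_{g-4};H^{\otimes i})\to H_k(\Gamma^1_g,\Gamma^1_{g-1};H^{\otimes i}),
\]
is an isomorphism for $k\leq 3g/4-c$ \cite[Theorem A and Section 5.5]{GKRW}.
\end{enumerate}

Fix two disjoint intervals in the root. We let $\sigma$ act at the first and perform all other multiplications at the second, so that they commute with $\sigma$. For a module $X$, let $X/\sigma$ be the cone of $\sigma$, and let $X/\sigma^\infty$ be the cone of $X\to X[\sigma^{-1}]$. The \emph{periodic homology} of $X$ is
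\[
P(X)=H_*(X/\sigma^\infty)[y^{-1}].
\]
Let $P^{\st}(X)\subseteq P(X)$ be the image of $H_*(X)[\sigma^{-1},y^{-1}]$. The \emph{socle} $\soc P(X)$ is the kernel of $\sigma$. It is the image of $H_*(X/\sigma)[y^{-1}]$.

For $a,b\geq1$, let $X_{a,b}$ be the total fiber of the square formed by $\sigma^a$ and $y^b$, graded so that $X_{a,b}\to X$ preserves degrees. Set $LX=\operatorname{colim}_{a,b}X_{a,b}$. There is an exact sequence
\begin{equation}\label{les}
H_{k-1}(LX)\to H_k(X/\sigma^\infty)\to P_k(X)\to H_{k-2}(LX).
\end{equation}

\begin{lem}\label{product}
A boundary connected sum $X\otimes X'\to X''$ induces a natural product $H_*(X/\sigma)\otimes H_*(X'/\sigma)\to H_*(X''/\sigma)$. It is the usual product when the second factor lifts to $H_*(X')$.
\end{lem}
\begin{proof}
The tensor product maps to $X''/(\sigma,\sigma')$, where $\sigma'$ adds a handle at another interval of the root. Sliding the handle gives a natural homotopy $\sigma\simeq\sigma'$. The induced action of $\sigma'$ on $X''/\sigma$ is then a map between the two terms of the cone, given by gluing a class in $H_1(\Gamma_2^2)=0$ to the root. So $\sigma'$ is naturally null on $X''/\sigma$, which gives a natural retraction $X''/(\sigma,\sigma')\to X''/\sigma$.
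\end{proof}

\subsection{Configuration spaces}
Suppose our surfaces carry $m$ labeled points or extra boundary circles. The \emph{reduced part} of the chain complex is the total fiber of the cube of maps that forget the points or cap the circles with discs. These maps have compatible sections up to homotopy. The full homology is therefore the sum of the reduced homologies over all subsets of the labels.

\begin{lem}\label{totaro}
Let $S$ be a connected surface with nonempty boundary. The reduced chains on the space of $m$ distinct framed points in $S$ have a finite filtration, natural for embeddings, with graded pieces that are sums of complexes $H_1(S)^{\otimes i}[i+s]$, where $i\leq m$ and $2s\geq m-i$. The term with $(i,s)=(m,0)$ occurs once, and is induced by the map to $S^m$.
\end{lem}
\begin{proof}
By \cite[Theorem 1]{Totaro}, the higher direct images of $\qq$ under the map to $S^m$ are sums of constant sheaves on diagonals, indexed by set partitions. Take the Leray filtration, and refine it by homological degree in each factor. A block of size $b$ contributes $\qq$ or $H_1(S)[1]$, shifted by $b-1$ plus the number of framing classes in the block. The reduced part omits exactly the terms in which a singleton contributes an unshifted $\qq$. In every other case the shift is at least $b/2$ for $\qq$, and at least $(b-1)/2$ for $H_1(S)[1]$.
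\end{proof}

Let $F_m$, $U_m$ and $T_m$ be the reduced modules of surfaces $\Sigma_g^1$ with, respectively, $m$ distinct framed points, $m$ distinct points, and $m$ arbitrary points. There are maps
\[
F_m\to U_m\to T_m\simeq\textstyle\bigoplus_g C_*(\Gamma_g^1;H^{\otimes m})[m].
\]
We identify framed points with extra boundary circles.

\section{Arc complexes}\label{arcs}

A \emph{marked surface} is a compact connected oriented surface $S$ with three boundary points $b_1,b_2,b_3$. A boundary circle containing none of them is \emph{free}. Let $\overline S$ be obtained by capping the free circles, and put $n=1-\chi(S)$. In this section and the next, reduced parts refer to the free circles.

An \emph{arc system} is an isotopy class of collections of arcs with disjoint interiors and connected complement, each joining two different marked points. The orientation orders the arcs leaving each $b_i$. A system $(a_1,\ldots,a_p)$ is \emph{ordered} if at every marked point the arcs leave in the order of their indices.

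Consider the augmented chain complex of systems of arcs from $b_1$ to $\{b_2,b_3\}$, with $p$-arc systems in degree $p$. Let $B(S)$ be its homotopy orbits under the mapping class group, and let $K(S)\subseteq B(S)$ be the part spanned by ordered systems.

\begin{prop}\label{star}
The reduced homology of $K(S)$ vanishes in degrees less than $n/2$.
\end{prop}

\subsection{The full complex}
We use the following theorem of Harer \cite[Theorem 1.4]{Harer}; see also \cite[Section 4]{Wahl}. Suppose two disjoint nonempty finite sets of boundary points together meet every boundary circle. Then the complex of nonseparating systems of arcs between them is $(N-2)$-connected, where $N$ is the first Betti number of the surface.

\begin{lem}\label{full}
The reduced homology of $B(S)$ vanishes in degrees less than $n/2$.
\end{lem}
\begin{proof}
Let $S$ have $m$ free circles and let $N=\dim H_1(\overline S)$, so that $n=N+m$. We can compute $B(S)$ on $\overline S$, by giving a system $\rho$ as coefficients the chains on $m$ framed points in $\overline S\smallsetminus\rho$. Apply Lemma \ref{totaro} to these coefficients.

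The group $H_1(\overline S\smallsetminus\rho)$ is the kernel of the surjection $H_1(\overline S)\to\qq^\rho$. Its $i$th tensor power thus has a resolution by sums of terms $H_1(\overline S)^{\otimes(i-l)}\otimes(\qq^\rho)^{\otimes l}$ in degree $-l$, for $0\leq l\leq i$. The arc complex with coefficients $(\qq^\rho)^{\otimes l}$ is a sum of augmented chain complexes of links of simplices $\tau$, each shifted by $|\tau|$. By Harer's theorem for $\overline S\smallsetminus\tau$, it has no homology below degree $N$.

A graded piece $H_1(\overline S\smallsetminus\rho)^{\otimes i}[i+s]$ therefore contributes only in degrees at least
\[
\max(N,i)+s\geq\frac{N+i}{2}+\frac{m-i}{2}=\frac n2.\qedhere
\]
\end{proof}

\subsection{The ordered complex}
\begin{proof}[Proof of Proposition \ref{star}]
We induct on $\dim H_1(\overline S)$, for all numbers of free circles. If $\overline S$ is a disc, then $K(S)=B(S)$.

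Number the arcs of a system by their order at $b_1$. The \emph{head} is the longest initial segment in which each arc precedes, at its other endpoint, all later arcs with that endpoint. The remaining arcs form the \emph{tail}, which is empty or has at least two arcs. Filtering $B(S)$ by the size of the tail gives a spectral sequence with
\[
E^1_0=H_*(K(S)),\qquad E^1_p=\bigoplus_\rho H_*(K(S\smallsetminus\rho))[p]\quad(p\geq2).
\]
Here $\rho$ runs over the orbits of tails with $p$ arcs, and $S\smallsetminus\rho$ is marked by the first corner at each $b_i$. Take reduced parts for the free circles of $S$ throughout. By Lemma \ref{full}, it suffices to show that $E^2_p$ vanishes in total degrees less than $n/2+1$ for $p\geq2$.

Cutting $\rho$ creates some new free circles. Each contains one of the $p-1$ inner corners at $b_1$, so there are at most $p-1$ of them. Decompose $H_*(K(S\smallsetminus\rho))$ into summands in which $t$ new circles are capped and the others are reduced. By induction, such a summand lies in total degrees at least
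\[
p+\frac{n-p-t}{2}=\frac n2+\frac{p-t}{2}.
\]
So in total degrees less than $n/2+1$, we must have $t=p-1$. Then every inner corner at $b_1$ lies in a bigon, so $\rho$ consists of $p$ parallel arcs, say from $b_1$ to $b_2$. Moreover, capping all the new circles is an isomorphism in these degrees.

Add to $\rho$ an arc $a$ from the first inner corner at $b_1$ to $b_3$. It joins different boundary circles of $S\smallsetminus\rho$, so $\rho\cup a$ is an arc system, and it is a tail. Its only face consisting of parallel arcs is $\rho$, because $p\geq2$. In the degrees under consideration, $d^1$ on this term is therefore, up to sign, the map
\[
H_*(K(S\smallsetminus(\rho\cup a)))\to H_*(K(S\smallsetminus\rho))
\]
that reglues $a$. Its composition with capping the new circle met by $a$ is an isomorphism, since it attaches a disc along a boundary interval. Hence $d^1$ surjects onto the term indexed by $\rho$. The case of arcs from $b_1$ to $b_3$ is symmetric.
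\end{proof}

\section{The Fomin--Kirillov algebra}\label{fk}

\subsection{Strategy}
We convert Proposition \ref{star} into the following periodicity theorem.

\begin{thm}\label{range}
In genus $g$, the homology of $LF_m$ and $LT_m$ vanishes in degrees less than $g+(m-1)/2$.
\end{thm}

In this section complexes are bigraded by $(n,k)$, where $n=1-\chi$ and $k$ is the homological degree. Thus $\sigma$ and $y$ have bidegrees $(2,0)$ and $(6,2)$. The \emph{excess} of a bidegree is $k-n/2$. We write $\epsilon(X)\geq c$ if the homology of $X$ lies in excess at least $c$. The complex $X_{a,b}$ is built from $X$ using shifts by $(-2a,-1)$ and $(-6b,-2b-1)$. Hence $\epsilon(X)\geq c$ implies $\epsilon(X_{a,b})\geq c$.

The Fomin--Kirillov algebra $\B$ \cite{FK} has a generator for each of the transpositions $r,s,t\in S_3$, with relations
\[
\partial_r^2=\partial_s^2=\partial_t^2=\partial_r\partial_s+\partial_s\partial_t+\partial_t\partial_r=\partial_s\partial_r+\partial_r\partial_t+\partial_t\partial_s=0.
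\]
We use two facts about it.
\begin{enumerate}
\item[(B1)] It is the subalgebra generated in length one of the quantum shuffle algebra for the braiding $s\otimes t\mapsto-t\otimes tst$. It is a Frobenius algebra with socle in length $4$ \cite{MS}.
\item[(B2)] We have $\Ext_\B(\qq,\qq)=\B^![\xi]$, where $\B^!$ is the quadratic dual and $\xi$ is a polynomial variable in $\Ext^4$ of length $6$ \cite{SV}.
\end{enumerate}

\subsection{Construction of the action}
Fix the number of free circles, and put the two root intervals just before $b_1$. Let $M$ be the reduced chain complex of the groupoid of all marked surfaces. Color an arc from $b_i$ to $b_j$ by the transposition $(ij)$. Let $N$ be the reduced total complex of the semisimplicial groupoid of marked surfaces with an ordered system, now allowing all three colors. As before, $p$-arc systems lie in degree $p$, and the faces forget arcs.

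We can also \emph{cut} the arc $a_i$ of an ordered system. Each side of the cut joins the earlier corner at one endpoint to the later corner at the other. Collapse each side to a point, named after its earlier corner. The remaining arcs form an ordered system on the new marked surface, and the colors after $a_i$ are conjugated by the color of $a_i$. Cutting and forgetting distinct arcs commute. Define
\[
\partial_t=\sum_{a_i\text{ of color }t}(-1)^{i-1}(\text{cut }a_i).
\]
This operator has bidegree $(-1,-1)$ and anticommutes with the differential of $N$. If $i<j$ have colors $s,t$, then cutting both arcs occurs with opposite signs in $\partial_s\partial_t$ and in $\partial_{sts}\partial_s$. So the relations of $\B$ hold, and $N$ is a differential graded $\B$-module. The action commutes with $\sigma$ and $y$.

\begin{lem}\label{cells}
The complex $M'=\RHom_\B(\qq,N)$ has a filtration, finite for each $n$, whose first term is $M$. The other graded pieces are sums of copies of $M$ shifted by $(p,p)$, with $p\geq2$.
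\end{lem}
\begin{proof}
Compute $M'$ by the cobar complex, and filter by the number of arcs plus the length in $\B$. This removes the face maps. Cutting all arcs identifies the associated graded of $N$, as a $\B$-module, with $M\otimes W$, where $W$ is the span of the words in the three colors. The graded dual of $W$ is the quantum shuffle algebra, on which the transpose of $\partial_t$ is multiplication by a generator, up to a sign depending on length. A connected graded braided Hopf algebra is free over a graded Hopf subalgebra. By (B1), $W$ is thus an injective $\B$-module, and the associated graded of $M'$ is $M\otimes W^\B$. Finally, $W^\B$ is $\qq$ in length zero and vanishes in length one.
\end{proof}

\begin{lem}\label{tor}
We have $\epsilon(\qq\otimes^{\mathbb L}_\B N)\geq 1/2$.
\end{lem}
\begin{proof}
Let $t=(23)$ and $E=\qq[\partial_t]/(\partial_t^2)$. Then $\RHom_E(\qq,N)$ is $N[x]$ with differential $d+x\partial_t$, where $x$ has bidegree $(1,0)$. Split each ordered system just before its first arc of color $t$. Filter by the size of the second part plus the exponent of $x$.

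After we cut the second part, the associated graded becomes $K\otimes W_t[x]$. Here $K$ is the sum of the reduced complexes $K(S)$, and $W_t$ is spanned by the empty word and the words starting with $t$. The differential on $W_t[x]$ is $x\partial_t$ followed by projection to $W_t$. Since $\partial_t(wt)=\partial_t(w)t+(-1)^{|w|}w$, appending $t$ with a sign contracts $(W_t,\partial_t)$. So the homology of $W_t[x]$ lies in bidegrees $(p,p)$, and Proposition \ref{star} gives $\epsilon(N[x])\geq0$.

Taking the cone of $x$ gives $\epsilon(N)\geq0$, and hence $\epsilon(\qq\otimes_E^{\mathbb L}N)\geq0$. Now $N[x^{\pm1}]/N[x]$ is $\qq\otimes_E^{\mathbb L}N$ shifted by $(-1,0)$. So the excess of $N[x^{\pm1}]$ is bounded below. As $x$ is invertible and lowers excess, $N[x^{\pm1}]$ is acyclic. Therefore $\qq\otimes_E^{\mathbb L}N$ is $N[x]$ shifted by $(1,1)$, and it has excess at least $1/2$.

Finally, compute $\qq\otimes_\B^{\mathbb L}N$ with a minimal resolution of $\qq$. A generator of homological degree $i$ and length $l$ changes excess by $i-l/2$. By (B2), this is at least $1/2$ when $i>0$. So any class of excess less than $1/2$ comes from $H_*(N)$. The map from $H_*(N)$ factors through $H_*(\qq\otimes_E^{\mathbb L}N)$, so the class is zero.
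\end{proof}

\subsection{Conclusion}
\begin{prop}\label{excess}
For all $a,b\geq 1$, we have $\epsilon(M_{a,b})\geq-3/2$.
\end{prop}
\begin{proof}
For a finite complex $Z$ of finite-dimensional $\B$-modules, let $\widehat H(Z)$ be the homology of the cone of
\[
\RHom_\B(Z,\B)\otimes^{\mathbb L}_\B N_{a,b}\to\RHom_\B(Z,N_{a,b}).
\]
It vanishes when $Z$ is perfect. We claim that $\widehat H(\qq)=0$.

By (S3) and Lemma \ref{totaro}, the homology of $M_{a,b}$ lies in a half-plane $k\geq3n/8-c$. By Lemma \ref{cells}, so does that of $M'_{a,b}$. Together with Lemma \ref{tor}, this confines $\widehat H(\qq)$ to the union of two half-planes, $k\geq 3n/8-c$ and $k\geq n/2-c$, after enlarging $c$. A nonzero group supported in such a union has no invertible operator of bidegree $(2,0)$ or $(6,2)$.

Let $\eta\in\B^!$ be the sum of the squares of the generators. In $\B^!$, two words of equal length are equal if each has at least two different letters and their products in $S_3$ agree. It follows that $\eta$ is central and $\B^!$ is finite over $\qq[\eta]$. Let $Z_1$ be the cone of $\eta$ on $\qq$. Since $\xi$ commutes with $\eta$, it extends to an endomorphism of $Z_1$, with cone $Z_2$. By (B2), $\Ext_\B(Z_2,\qq)$ is finite-dimensional, so $Z_2$ is perfect.

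Thus $\xi$, of bidegree $(6,2)$, is invertible on $\widehat H(Z_1)$, and this group is zero. Then $\eta$, of bidegree $(2,0)$, is invertible on $\widehat H(\qq)$, which proves the claim.

By (B1), $\RHom_\B(\qq,\B)$ is $\qq$ in bidegree $(-4,-4)$. The claim and Lemma \ref{tor} give $\epsilon(M'_{a,b})\geq1/2-2$. The pieces of $M'/M$ in Lemma \ref{cells} raise excess by at least $1$, and a connecting map lowers it by $1$. Induction on $n$, which is bounded below on $M_{a,b}$, gives the same bound for $M_{a,b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Take $m$ free circles, and place $b_1,b_2,b_3$ on three different circles, so that $n=2g+m+2$. The module $F_m$ is a retract of this part of $M$. Proposition \ref{excess} gives the stated bound for $(F_m)_{a,b}$.

By Lemma \ref{totaro}, the fiber of $F_m\to T_m$ is built from modules $T_i[s]$ with $2s\geq m-i$, where $i<m$ or $s>0$. The bound for $(T_m)_{a,b}$ follows by induction on $m$ and on the homological degree. Now take the colimit over $a$ and $b$.
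\end{proof}

\section{The periodic homology}\label{periodic}

\subsection{Strategy}
For a module with $m$ points, the \emph{defect} of a class of genus $g$ and degree $k$ is
\[
w=3k/2-g-m\in\tfrac12\zz.
\]
Multiplication by $y$ identifies all the groups in $P(X)$ of defect $w$. We write $P(X)_w$ for any one of them, and $P_w=P(R)_w$. The map $\sigma$ lowers defect by $1$, and differentials lower it by $3/2$. Capping a boundary circle with a one-holed torus gives a map $D\colon F_m\to F_{m-1}$ that preserves defect.

For $w\in\zz$, let $Q_w$ be the quotient of $\qq[t_i:i\in I]$ by the monomials of degree at least $w$. For $w\notin\zz$, let $Q_w=0$. Put $h_w=\dim Q_w$.

\begin{thm}\label{layer}
For all $w$ and $m$, we have $P_w=P^{\st}_w\cong Q_w$, and $D^m\colon P(F_m)_w\to P_w$ is an isomorphism.
\end{thm}

The proof is by induction on $w$. Known relations give a lower bound on these groups, and the Hodge star gives an upper bound.

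\subsection{The lower bound}
Let $a=(a_1,\ldots,a_m)$ have entries in $I\cup\{0\}$, and put $\|a\|=\sum(a_j-1)$. For a stable homology class $f$ with $m$ distinct points, define
\[
\Phi_a(f)=\Big\langle f,\ \exp\Big(-\sum_{i\geq1}\ell_i\kappa_i\Big)\prod_{j=1}^m\frac{C_{a_j}(\psi_j)}{\Psi(\psi_j)}\Big\rangle\in\qq[[t]].
\]
Here the $\kappa$ classes are pulled back from the space without points. For $m=0$ this is a ring homomorphism $\Phi$, and each $\Phi_a$ is linear over it. The series $\Phi(y)$ is a unit, since $\ell_1(0)=60$. Also $\Phi_a(\psi_j\cap f)=\Phi_{a'}(f)$, where $a'$ is obtained by adding $3$ to $a_j$.

Pixton's relations \cite{PixtonConj,PPZ}, restricted to $\M_{g,m}$, say the following. If $f$ has degree $2d$ and comes from genus $g$, then $\Psi(0)^{2-2g}\Phi_a(f)$ has no term $t^\lambda$ for which $3d-g-1-\sum a_j-|\lambda|$ is even and nonnegative. Apply this in genera $g$ and $g+1$ to the lowest terms of $\Phi_a(f)$. We find that $\Phi_a(f)$ has no terms of degree less than $3d-g-\sum a_j$. So $\Phi_a$ induces a map from the defect $w$ part of $P^{\st}$ to $Q_{w-\|a\|}$, under which $\sigma$ becomes truncation.

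\begin{lem}\label{lower}
The map $(\Phi_a)\colon P^{\st}(U_m)_w\to\bigoplus_{a\in I^m}Q_{w-\|a\|}$ is surjective.
\end{lem}
\begin{proof}
Comparing coefficients gives
\begin{equation}\label{ode}
C_0+C_1=144z(6zC_0'+C_0).
\end{equation}
If $C_1/C_0$ were rational, then so would be $C_0'/C_0$, and $C_0$ would converge. It diverges, so $C_0$ and $C_1$ are independent over $\qq(z)$.

For $m=0$, the image is a unit times the subalgebra of $Q_w$ generated by the $\ell_i/\ell_1^i$. It suffices to show that no nonzero tangent vector $(c_i)$ at $t=0$, of finite support, kills all these functions. Such a vector would satisfy $\sum c_iC_i=\alpha C_0+\beta zC_0'$ for constants $\alpha,\beta$. By \eqref{ode}, the coefficient of $C_1$ on the right is $\beta/864z$, while on the left it is a polynomial. So $\beta=0$, and then all $c_i$ vanish.

For general $m$, the case $m=0$ shows that the image is a $\qq[t]$-submodule. By Nakayama's lemma, we can check surjectivity at $t=0$. There it follows because the series $C_a/C_0$, for $a\in I$, are linearly independent modulo constants.
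\end{proof}

\subsection{From framed points to twisted coefficients}
We use two filtrations. The first comes from the Serre spectral sequence for the framing circles. It filters $U_m$ with one graded piece for each $a\in I^m$. This piece is $F_J$, for $J=\{j:a_j\equiv1\bmod 3\}$, tensored with the dual of $\prod\psi_j^{\lfloor a_j/3\rfloor}$. Its defect is shifted by $\|a\|$, which is at least $2$ unless $a=(1,\ldots,1)$.

The second filters $T_m$ by the codimension of the diagonals. By the Thom isomorphism, it has a graded piece $U_J$ for each set partition of $\{1,\ldots,m\}$ and each set $J$ of blocks containing all singletons. A block of size $b$ shifts the defect by $2b-2$ if it is in $J$, and by $2b-3$ otherwise.

Together they give a filtration of $T_m$ by shifts of modules $F_J$. These are indexed by \emph{decorated partitions}: each block carries some $a\in I\cup\{0\}$, nonzero for singletons, and shifts the defect by
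\begin{equation}\label{shift}
a+2b-3.
\end{equation}
The \emph{bottom} piece is $F_m$, and all other pieces have positive shift.

Let $(*_e)$ be the following statement: for all $w<e$ and all $m$, we have $\dim P_w=h_w$, and $D^m$ is injective on $P(F_m)_w$.

\begin{lem}\label{degenerate}
Assume $(*_e)$. Then $\dim P(F_m)_w=h_w$ for $w<e$. In both spectral sequences for periodic homology, no nonzero differential starts in defect at most $e+3/2$. In particular, they degenerate in defects $w\leq e$, and $P(F_m)_w\to P(T_m)_w$ is injective there. For a given $m$, only the cases of $(*_e)$ with at most $m$ points are needed.
\end{lem}
\begin{proof}
Consider $U_m$. For $w<e$, the $E^1$ page has dimension at most $\sum_a h_{w-\|a\|}$. Lemma \ref{lower} forces equality. Hence $\dim P(F_m)_w=h_w$ and
\begin{equation}\label{stable}
P(U_m)_w=P^{\st}(U_m)_w\qquad(w<e).
\end{equation}
For $w\leq e+3/2$, the terms of $E^1$ other than the bottom have total dimension $\sum_{a\neq(1,\ldots,1)}h_{w-\|a\|}$. The cap products with the $\psi_j$ kill the image of the bottom piece. On $P^{\st}$ they determine every $\Phi_a$ with $a\neq(1,\ldots,1)$. By Lemma \ref{lower}, the quotient of $P(U_m)_w$ by the image of the bottom has at least the dimension just computed. So all these terms survive.

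Now consider the diagonal filtration of $T_m$, in defect at most $e+3/2$. Its spectral sequence in stable homology degenerates, because by (S2) it lies in even degrees. By \eqref{stable}, every term with shift at least $2$ comes from stable homology, and so consists of permanent cycles. The term with shift zero supports no differential.

A term with shift $1$ is a copy of $P(U_{m-2})$, for a partition with a single block of size two, not in $J$. Let $\omega\in H\otimes H$ be the symplectic tensor in genus $3$. For $x\in P(U_{m-2})$, the product $x\cdot(y\otimes\omega)$ is a permanent cycle of filtration one. Its component in this term is $\pm6yx$, since the intersection pairing sends $\omega$ to $\pm6$. Its other component has shift $2$. As $y$ is invertible, the term with shift $1$ also consists of permanent cycles.
\end{proof}

Let $v$ be a generator of $H_0(\Gamma_1^1;\Lambda^2H)$, viewed as a class of defect zero in $H_2(T_2)$.

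\begin{lem}\label{nu}
There is a genus one class $\nu\in H_2(F_2/\sigma)$ that maps to $v$ and satisfies $D^2\nu=cy$ in $H_2(R/\sigma)$, with $c\neq0$.
\end{lem}
\begin{proof}
Let two points run independently around two simple loops in $\Sigma_1^1$ that cross once. Give them the constant framing of the torus, and remove the positions near the collision. We obtain a punctured torus in the configuration space. Its boundary is the loop in which one point circles the other inside a disc. Up to a scalar, this is a class $\nu$ mapping to $v$. The boundary is $(\tau_0\tau_1^{-1}\tau_2^{-1})^{\pm1}$, where the $\tau_i$ are the boundary twists of $\Sigma_0^3$ and $\tau_0$ is at the root.

By (S1), $D^2\nu$ is a multiple of $y$. Pair it with the relative cocycle formed by the signature cocycle of $\Gamma_3^1$ and Meyer's function $\phi$ on the closed genus two mapping class group. Pushing handles acts trivially on $H$, so the signature cocycle contributes zero. In the closed genus two surface, $\tau_0$ is trivial and $\tau_1,\tau_2$ are separating twists. The function $\phi$ is additive on the Torelli group and equals $\pm4/5$ on a separating twist \cite{Matsumoto}. So the pairing is nonzero.
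\end{proof}

Put $f=D\nu\in H_2(F_1/\sigma)$, so that $Df=cy$. The image of $f$ in $H_2(T_1/\sigma)$ lifts to $H_2(T_1)$, because $H_0(\Gamma_1^1;H)=0$. Assume $(*_e)$. By Lemma \ref{product} and the injectivity in Lemma \ref{degenerate}, multiplication by $f$ and by $\nu$ is then well defined on $\soc P(F_m)_w$ for $w\leq e$.

Let $S_j$ permute the last $j$ of $m+j$ points. Then $T_{m+j}^{S_j}$ is a shift of the module with coefficients $H^{\otimes m}\otimes\Lambda^jH$.

\begin{lem}\label{inject}
Assume $(*_e)$. Then $v\colon P(T_{m+j})_e^{S_j}\to P(T_{m+j+2})_e^{S_{j+2}}$ is injective.
\end{lem}
\begin{proof}
As $\sigma$ is locally nilpotent, it suffices to treat a nonzero socle element $x$ of defect at most $e$. By Lemma \ref{degenerate}, the periodic homology of each stage of the filtration injects. So $x$ is a socle element of the first stage containing it, and it lifts to the homology of that stage modulo $\sigma$. Multiplying this lift by $\nu$ and symmetrizing computes the leading term of $xv$. By degeneration, it suffices to see that this leading term is nonzero.

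Suppose $x$ is not in the bottom piece. Then each component of its leading term is detected by applying $D$ to all framed points. Multiplication by $\nu$ multiplies the result by $cy$. There is no cancellation on symmetrizing, because adding two singletons with $a=1$ is injective on orbits of decorated partitions.

Suppose $x$ is in the bottom piece. Choose $r\leq j$ maximal with $D^rx\neq0$, where $D$ is applied to the symmetric points. Apply $D^{r+2}$ to the symmetrization of $x\nu$. The terms that cap both new points give a nonzero multiple of $yD^rx$. The others involve $(D^{r+1}x)f$ or $(D^{r+2}x)\nu$, and vanish.
\end{proof}

\subsection{The upper bound}
\begin{lem}\label{upper}
Assume $(*_e)$. For fixed $m$ and large $j$, we have $\dim P(F_{m+j})_e^{S_j}\leq h_e$.
\end{lem}
\begin{proof}
Consider the stable homology
\[
\Omega=\Big(\bigoplus_{g,b}H_*(\Gamma_g^1;H^{\otimes m}\otimes\Lambda^bH)\Big)[\sigma^{-1}].
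\]
The diagonal filtration is multiplicative and degenerates stably. As in \cite{Looijenga,Kawazumi}, it gives $\Omega$ a basis over $\qq[\sigma^{\pm1}]$ of monomials in classes $x_{A,b,i}$ of genus zero. Such a class corresponds to a block with a set $A$ of labeled points, $b$ unlabeled points, and the dual of $\psi^i$. It has group homology degree $|A|+b+2i-2$. We require $i\geq1$ if $|A|+b=1$. Empty blocks have $i\geq2$ and are dual to $\kappa_{i-1}$. In each monomial the nonempty sets $A$ partition $\{1,\ldots,m\}$. Up to a scalar, $v=\sigma x_{\varnothing,2,0}$.

The symplectic Hodge star $\Lambda^jH\cong\Lambda^{2g-j}H$ is equivariant and compatible with boundary connected sum. It exchanges $\sigma$ and $v$, and it sends $y$ to a class $y^*\in H_2(\Gamma_3^1;\Lambda^6H)$. Therefore
\begin{equation}\label{hodge}
\Big(\bigoplus_jP(T_{m+j})^{S_j}\Big)[v^{-1}]\cong\big(\Omega[v^{-1}]/\Omega\big)[1/y^*].
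\end{equation}
Under this isomorphism, a class in $H_k(\Gamma_g^1;H^{\otimes m}\otimes\Lambda^bH)$ on the right has defect $(3k+m-b)/2$. So $x_{A,b,i}$ has defect
\begin{equation}\label{shift2}
2|A|+b+3i-3.
\end{equation}
For degree reasons, $y^*$ is a multiple of $\sigma^3x_{\varnothing,3,0}^2$ modulo $v$. Thus the right side of \eqref{hodge} is either zero or obtained by inverting $x_{\varnothing,3,0}$. In a fixed multidegree, the exponents of $\sigma$ and $x_{\varnothing,3,0}$ are determined by the other factors. By Lemma \ref{inject}, $\dim P(T_{m+j})_e^{S_j}$ is at most the number of products of defect $e$ formed from
\begin{itemize}
\item a positive power of $v^{-1}$, which has defect $1$ on the right, and
\item a monomial in the $x_{A,b,i}$ other than $x_{\varnothing,2,0}$ and $x_{\varnothing,3,0}$.
\end{itemize}

On the other hand, Lemma \ref{degenerate} computes $\dim P(T_{m+j})_e^{S_j}$. The bottom piece contributes $\dim P(F_{m+j})_e^{S_j}$. Every other orbit of decorated partitions, of shift $s$, contributes $h_{e-s}$. Indeed, its stabilizer acts trivially, since capping all points by $D$ is injective and invariant.

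We compare $\sum h_{e-s}$, summed over all orbits, with the count above. For large $j$, we can ignore the unlabeled singletons with $a=1$, which have shift zero. By \eqref{shift}, a block with labeled set $A$ and $b$ unlabeled points has shift $2|A|+a+2b-3$. The series
\[
\sum_w h_wq^w=\frac{q}{1-q}\prod_{i\in I}\frac1{1-q^i}
\]
accounts for the powers of $v^{-1}$ and for empty blocks with $a=i+3$. Now
\[
\sum_{a\in I\cup\{0\},\ b\geq0}q^{a+2b}=\frac{1+q}{(1-q^3)(1-q^2)}=\frac1{(1-q)(1-q^3)}=\sum_{b,i\geq0}q^{b+3i}.
\]
So, for each $A$, the decorated blocks match the classes $x_{A,b,i}$, with shifts equal to the defects \eqref{shift2}. The omissions also match: both sides omit the terms of defect at most zero when $A=\varnothing$, and the term of defect $-1$ when $|A|=1$. The two counts are equal, so the bottom piece contributes at most $h_e$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{layer}]
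We first prove $(*_{1/2})$. Let $w\leq0$, and represent $P(T_m)_w$ in a degree $k\in\{m-2,m-1\}$. Then $k-2<g+(m-1)/2$. By \eqref{les} and Theorem \ref{range}, $P(T_m)_w$ is a quotient of $H_k(T_m/\sigma^\infty)$, which is zero because $k<m$.

Suppose $P(F_m)_w\neq0$ for some $w\leq0$. By (S2), we can choose $w$ minimal among the modules with at most $m$ points, and then decrease $m$ if necessary. Lemma \ref{degenerate} embeds this group in $P(T_m)_w=0$, a contradiction.

Now assume $(*_e)$. Fix $m$, take $j$ large, and put $G=P(F_{m+j})_e^{S_j}$. By Lemmas \ref{degenerate} and \ref{upper}, the dimension of $P(U_{m+j})_e^{S_j}$ is at most that of the $S_j$-invariants of the target in Lemma \ref{lower}. So this group comes from stable homology, and $(\Phi_a)$ is injective on it. The $\psi$ classes kill $G$, so $\Phi_{(1,\ldots,1)}$ embeds $G$ in $Q_e$. Hence
\[
\dim\soc G\leq h_e-h_{e-1}.
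\]
The map $D^{m+j}\colon\soc G\to\soc P_e$ is surjective, as we see by multiplying with $f^{m+j}$ and symmetrizing. Lemma \ref{lower} gives
\[
\dim\soc P_e\geq\dim P_e-h_{e-1}\geq h_e-h_{e-1}.
\]
So equality holds throughout. Thus $\dim P_e=h_e$, and $D^{m+j}$ is injective on $\soc G$.

If $x\in P(F_m)_e$ and $D^mx=0$, then $\sigma x=0$ by $(*_e)$. The symmetrization of $xf^j$ lies in $\soc G$ and is killed by $D^{m+j}$, so it is zero. Applying $D^j$ gives $x=0$. This proves $(*_{e+1/2})$. The theorem now follows from Lemmas \ref{lower} and \ref{degenerate}.
\end{proof}

\section{Closed surfaces}\label{closed}

\subsection{The relative homology}
The scanning map \cite{MW,GMTW} sends $B\Gamma_g^r$ to a component $Y$ of a path space in the classifying space of the cobordism category. It is compatible with gluing cobordisms, which act on these path spaces by equivalences. We have $H^*(Y)=\qq[\kappa_1,\kappa_2,\ldots]$, and for $r\geq1$ the map identifies $H_*(Y)$ with the stable homology. Put
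\[
A^r(g,k)=H_k(Y,B\Gamma_g^r).
\]
Number the boundary circles $0,\ldots,r-1$, and let $e_i$ cap circle $i$ with a disc. For $r\geq1$ and $k\leq g$, Theorem \ref{range} and \eqref{les} identify $A^r(g,k)$ with periodic homology. Theorem \ref{layer} then gives the following in this range.
\begin{enumerate}
\item[(P1)] The group $A^r(g,k)$ is zero for odd $k$, and $A^1(g,2d)\cong Q_{3d-g}$ via $\Phi$.
\item[(P2)] Multiplication by $y$ at any boundary circle is an isomorphism.
\item[(P3)] Capping the last circle by a disc and by a torus gives an isomorphism
\[
(e_r,D)\colon A^{r+1}(g,k)\to A^r(g,k)\oplus A^r(g+1,k).
\]
\end{enumerate}
Define $s\colon A^r(g,k)\to A^{r+1}(g,k)$ by $e_rs=1$ and $Ds=0$. Let $\pi=e_0s$, acting on $A^1(g,k)$.

\begin{lem}\label{projector}
For $g\geq 2$ and $k\leq g$, the map $\pi$ is a projector, and capping identifies $A^0(g,k)$ with $A^1(g,k)/\ker\pi$.
\end{lem}
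\begin{proof}
The spaces $B\Gamma_g^{p+1}$, with faces $e_i$, form a semisimplicial resolution of $B\Gamma_g$. This is the resolution by discs of \cite{RW}. The rows of the relative spectral sequence are the complexes $A^{\bullet+1}(g,k)$, with differential $\delta=\sum(-1)^ie_i$.

For $r\geq2$, the map $s$ commutes with $e_0,\ldots,e_{r-1}$ by (P3), so $\delta s=s\delta+(-1)^r$ on $A^r$. The rows with $k\leq g$ are thus exact in positive degrees, and $A^0=A^1/\delta A^2$. On $A^1$ we have $\delta s=\pi-1$. Applying $\delta$ to the identity on $A^2$ gives $\pi\delta=0$. So $\pi$ is a projector with kernel $\delta A^2$.
\end{proof}

Define $a(n)$ by $\sum_n a(n)q^n=(1-q^2)^{-1}\prod_{i\in I}(1-q^i)^{-1}$. Then $\dim V_{g,d}=a(3d-g-1)$ and $h_w=a(w-1)+a(w-2)$.

\begin{lem}\label{rank}
Fix $w=3d-g$. For large $d$, the rank of $\pi$ on $A^1(g,2d)$ is $a(w-1)$.
\end{lem}
\begin{proof}
Write $A_w=A^1(g,2d)$ and $G_w=A^2(g,2d)$. Decompose $G_w=G_w^+\oplus G_w^-$ under the exchange of the two circles, and put $b_w=\dim G_w^-$. Then $\ker\pi=e_1G_w^-$, and $\dim G_w=h_w+h_{w-1}$ by (P3).

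Gluing a pair of pants gives maps $\alpha\colon A_w\to G_w^+$ and $\beta\colon G_w\to A_{w-1}$, with $e_1\alpha=1$ and $\beta\alpha=\sigma$. Let $\gamma\colon G_w^\pm\to G_{w-1}^\mp$ be the difference of the stabilizations at the two circles. Then $\gamma\alpha=0$, $\beta\gamma=0$ and $e_1\gamma=\sigma e_1-D$. By (P3), the kernel of $e_1\gamma$ is $\im\alpha$. Applying $e_1\gamma$ to $G_w^+$ gives
\[
b_{w-1}\geq\dim e_1G_{w-1}^-\geq h_{w-1}-b_w.
\]
Also $\gamma$ embeds $G_w^-$ in the kernel of the surjection $\beta\colon G_{w-1}^+\to A_{w-2}$. So $b_w\leq h_{w-1}-b_{w-1}$, and all these inequalities are equalities. Thus $e_1$ is injective on $G_w^-$, and $b_w=a(w-2)$ by induction. The rank of $\pi$ is $h_w-b_w=a(w-1)$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Define $\tau\colon A^1(g,2d)\to V_{g,d}^\vee$ by taking the coefficients of the relevant $t^\lambda$ in $\Psi(0)^{2-2g}\Phi(x)$. It is surjective by (P1). Its composition with $H_{2d}(Y)\to A^1(g,2d)$ is the transpose of $\FZ_{g,d}$. We claim that
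\begin{equation}\label{claim}
\tau\pi=\tau\qquad\text{and}\qquad\operatorname{tr}\pi=\dim V_{g,d}.
\end{equation}

Replace $(g,d)$ by $(g+3j,d+j)$, and use $y^j$ to regard the resulting maps $\pi_j,\tau_j$ as defined on $A^1(g,2d)$. For large $j$, the second equation is Lemma \ref{rank}. For large $j$, every element of $A^1$ also comes from $H_*(Y)$, by Theorem \ref{layer}. If the element lies in $\ker\pi_j$, then its lift comes from the closed moduli space, by Lemma \ref{projector}. The Faber--Zagier relations vanish on such a class, which gives the first equation.

Let $y_0,y_1$ denote multiplication by $y$ at the two circles. By (P2), $u=y_1^{-1}y_0$ is an automorphism of $A^2(g,2d)$. Since $sy=y_0s$ and $e_0y_1=ye_0$, we have $\pi_j=e_0u^js$. Likewise, $\tau_j$ differs from $\tau$ by multiplication by the $j$th power of the unit $\Psi(0)^{-6}\Phi(y)$. So the matrix entries of both maps are linear combinations of functions $j^i\mu^j$ with $\mu\neq0$. Such a function vanishes identically if it vanishes for large $j$. This proves \eqref{claim} for $j=0$.

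By Lemma \ref{projector}, $\tau$ therefore induces an isomorphism $A^0(g,2d)\cong V_{g,d}^\vee$, and $A^0(g,k)=0$ for odd $k\leq g$. The theorem is now the cohomology sequence of the pair $(Y,B\Gamma_g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{marked}]
The case $n=0$ is part of Theorem \ref{main}. For $n\geq1$, scanning and the cotangent lines give a map $\M_{g,n}\to Y\times(\mathbb{CP}^\infty)^n$. It is a map of fibrations over $(\mathbb{CP}^\infty)^n$, given on fibers by $B\Gamma_g^n\to Y$. By (P1) and the Serre spectral sequence, its relative cohomology vanishes in odd degrees at most $g$. So pullback is surjective in even degrees less than $g$.
\end{proof}

\section{Final step: counting partitions}\label{final}

Let $p(d)$ be the number of partitions of $d$. For $2d\leq g$, Theorem \ref{main} gives
\[
\dim R^d(\M_g)=p(d)-a(3d-g-1)+\dim\ker\FZ_{g,d}.
\]

\begin{lem}\label{monotone}
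We have $\dim\ker\FZ_{g,d-1}\leq\dim\ker\FZ_{g,d}$.
\end{lem}
\begin{proof}
The vector field $\theta=\partial/\partial t_3+\sum_{i\in I}t_i\,\partial/\partial t_{i+3}$ satisfies $\theta\Psi=z\Psi$. It therefore multiplies $\exp(-\sum\ell_i\kappa_i)$ by $-\kappa_1$. It is locally nilpotent on $\qq[t]$ and sends $t_3$ to $1$, so it is surjective. Its transpose is an injection $V_{g,d-1}\to V_{g,d}$ preserving the kernels.
\end{proof}

Hence $\dim R^d(\M_g)-\dim R^{g-2-d}(\M_g)$ is at least
\begin{align*}
E_1(d)&=p(d)-p(d-1)-a(d-2)+a(d-5)&&\text{if }g=2d+1,\\
E_2(d)&=p(d)-p(d-2)-a(d-1)+a(d-7)&&\text{if }g=2d.
\end{align*}

\begin{lem}\label{positive}
We have $E_1(d)>0$ for $d\geq12$, and $E_2(d)>0$ for $d\geq15$.
\end{lem}
\begin{proof}
We write $E_1,E_2$ also for the generating functions, and compare series coefficientwise. Let $Z=\sum Z_nq^n$ count partitions with parts in $I\smallsetminus\{1,3\}$. Let $N=\sum N_nq^n$ count partitions with parts $3$ and $5,8,11,14,\ldots$. From the definitions,
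\[
E_1=\frac{Z}{1-q^2}\Big(N-\frac{q^2}{1-q}\Big),\qquad E_2=(1+q)E_1-qZ.
\]
Expanding gives
\[
E_1/Z=1-q^4-q^6-q^7-q^9+q^{11}+2q^{13}+3q^{14}+3q^{15}+6q^{16}+7q^{17}+8q^{18}+12q^{19}+\cdots.
\]
The later coefficients are nondecreasing in each parity, since $N_n\geq1$ for $n\geq8$. Let $s_1,s_2$ be the first two elementary symmetric functions of $q^4,q^6,q^7,q^9,q^{10}$. Then $E_1/Z=1-s_1+s_2+S$, where
\[
S=2q^{14}+2q^{15}+4q^{16}+6q^{17}+8q^{18}+11q^{19}+\cdots
\]
and all further coefficients are at least $8$.

The product $(1-s_1+s_2)Z$ counts a partition with multiplicity $1-r+\binom r2\geq0$, where $r$ is the number of distinct parts it has from $\{4,6,7,9,10\}$. In particular, its coefficients in degrees $12$ and $13$ are positive. The series $SZ$ is positive in all degrees at least $14$. This proves the first claim, and shows that $E_2\geq((1+q)S-q)Z$.

Let $n\geq14$. In a partition counted by $Z_n$, remove parts in increasing order until their sum $i$ is at least $14$. For given $i$, the removed parts are determined by all but the last. So there are at most $\min(Z_i,15)$ possibilities, as $Z_0+\cdots+Z_{13}=15$. Hence
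\[
Z_n\leq\sum_{i=14}^n\min(Z_i,15)\,Z_{n-i}.
\]
For $i=14,15,16,17$, we have $Z_i=3,3,6,4$, while the coefficient of $q^{i+1}$ in $(1+q)S$ is $4,6,10,14$. For $i\geq18$, that coefficient is at least $16$. Since $Z_0=1$, it follows that $E_2(n+1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gor}]
For $g\leq23$, the ring is Gorenstein by Faber's computations. Its socle is nonzero in cohomology, so it injects into cohomology.

For every $g$, the top nonzero codimension is $g-2$ \cite{LooijengaTaut,Faber}. So the Gorenstein property forces $\dim R^d=\dim R^{g-2-d}$. By Lemmas \ref{monotone} and \ref{positive}, this fails for odd $g\geq25$ and even $g\geq30$.

For $g=24,26,28$, the quotient by the Faber--Zagier relations is known to be larger than the Gorenstein quotient in codimension $g/2$. These are the ``missing relations'' described in \cite[Sections 1, 2.2 and 3.2]{Pixton}. By Corollary \ref{fzcor}, they are nonzero classes.

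All of these failures occur in codimension at most $g/2$, so they persist in cohomology.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CL} S. Canning and H. Larson, \emph{On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem{CLP} S. Canning, H. Larson, and S. Payne, \emph{Extensions of tautological rings and motivic structures in the cohomology of $\overline{\M}_{g,n}$}, Forum Math. Pi \textbf{12} (2024).

\bibitem{CGP} M. Chan, S. Galatius, and S. Payne, \emph{Tropical curves, graph complexes, and top weight cohomology of $\M_g$}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem{ETW} J. Ellenberg, T. Tran, and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

\bibitem{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

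\bibitem{Faber} C. Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem{FK} S. Fomin and A. N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Advances in geometry, Birkh\"auser, 1999.

\bibitem{GKRW} S. Galatius, A. Kupers, and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES \textbf{130} (2019).

\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann, and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. \textbf{202} (2009).

\bibitem{Harer} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. \textbf{121} (1985).

\bibitem{HVW} O. Harr, M. Vistrup, and N. Wahl, \emph{Disordered arcs and Harer stability}, High. Struct. \textbf{8} (2024).

\bibitem{Kawazumi} N. Kawazumi, \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}, Adv. Stud. Pure Math. \textbf{52} (2008).

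\bibitem{Kong} B. Kong, \emph{A candidate for a new tautological relation on $\overline{\M}_{4,27}$ in Chow}, arXiv:2612.25496.

\bibitem{LooijengaTaut} E. Looijenga, \emph{On the tautological ring of $\M_g$}, Invent. Math. \textbf{121} (1995).

\bibitem{Looijenga} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. \textbf{165} (2007).

\bibitem{Matsumoto} Y. Matsumoto, \emph{Lefschetz fibrations of genus two: a topological approach}, Topology and Teichm\"uller spaces, World Scientific, 1996.

\bibitem{MS} A. Milinski and H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. \textbf{267} (2000).

\bibitem{PP} R. Pandharipande and A. Pixton, \emph{Relations in the tautological ring of the moduli space of curves}, Pure Appl. Math. Q. \textbf{17} (2021).

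\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, \emph{Relations on $\overline{\M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{PixtonConj} A. Pixton, \emph{Conjectural relations in the tautological ring of $\overline{\M}_{g,n}$}, arXiv:1207.1918.

\bibitem{Pixton} A. Pixton, \emph{The tautological ring of $\M_{25}$ is not Gorenstein}, arXiv:2609.15949.

\bibitem{Polishchuk} A. Polishchuk, \emph{Lie symmetries of the Chow group of a Jacobian and the tautological subring}, J. Algebraic Geom. \textbf{16} (2007).

\bibitem{RW} O. Randal-Williams, \emph{Resolutions of moduli spaces and homological stability}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{RWchromatic} O. Randal-Williams, \emph{A chromatic approach to homological stability}, preprint, 2025.

\bibitem{SV} D. \c{S}tefan and C. Vay, \emph{The cohomology ring of the $12$-dimensional Fomin--Kirillov algebra}, Adv. Math. \textbf{291} (2016).

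\bibitem{Totaro} B. Totaro, \emph{Configuration spaces of algebraic varieties}, Topology \textbf{35} (1996).

\bibitem{vanZelm} J. van Zelm, \emph{Nontautological bielliptic cycles}, Pacific J. Math. \textbf{294} (2018).

\bibitem{Wahl} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of moduli, Vol. III, Int. Press, 2013.

\bibitem{Yin} Q. Yin, \emph{Cycles on curves and Jacobians: a tale of two tautological rings}, Algebr. Geom. \textbf{3} (2016).

\end{thebibliography}
\end{document}
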